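\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[subsection]
\newtheorem*{Theo*}{Theorem}
\newtheorem{Defi}[Theo]{Definition}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{{\mathbf{Q}_p}}
\newcommand{\Zp}{{\mathbf{Z}_p}}
\newcommand{\Fp}{{\mathbf{F}_p}}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\newcommand{\Fpb}{\overline{\mathbf{F}}_p}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\tE}{\widetilde{\mathbf{E}}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\tR}{\widetilde{\mathcal{R}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
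\newcommand{\calL}{\mathcal{L}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Xred}{\mathcal{X}_{d,\mathrm{red}}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\dst}{\mathbf{D}_{\mathrm{st}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}

\title[Irregular crystalline lifts]{Irregular crystalline lifts and $p$-adic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Emerton and Gee proved that every mod $p$ representation of the Galois group of a $p$-adic field has a crystalline lift with regular Hodge-Tate weights.
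In this article, we show that a general representation has no crystalline lift with many repeated weights, however large the weights are allowed to be.
We first prove that lattices in semi-stable representations of a given rank are overconvergent uniformly in the weights and in the coefficient field.
We then bound the dimension of the Zariski closure of their reductions in terms of the multiplicities of the weights.
In particular, for every $p$-adic field $F$ of degree at least three and every rank at least two, a general mod $p$ representation has no $F$-analytic crystalline lift.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction/Notation}
\label{1}

Let $K$ be a finite extension of $\Qp$.
In \cite{EG23}, Emerton and Gee proved that every continuous representation $\rhob: G_K \to \GL_d(\Fpb)$ is the reduction of a crystalline representation with regular Hodge-Tate weights.
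Their proof rests on the moduli stack $\calX_d$ of \'etale $(\phi,\Gamma)$-modules of rank $d$.
Its underlying reduced stack $\Xred$ is equidimensional of dimension $[K:\Qp]d(d-1)/2$, and the representations $\rhob$ are its $\Fpb$-points.

There are situations in which regular weights are not available.
The basic one is the theory of Lubin-Tate $(\phi,\Gamma)$-modules for a subfield $F \subseteq K$.
A Hodge-Tate representation of $G_K$ over $\Qpb$ is called $F$-analytic if its weights are zero at each embedding $K \to \Qpb$ which is not the identity on $F$.
For $K=F$, Kisin and Ren \cite{KR09} extended the theory of Wach modules to the $F$-analytic crystalline representations, and Berger \cite{Ber16} proved that $F$-analytic representations are overconvergent.
Pham \cite{Pha23} constructed the Lubin-Tate version of $\calX_d$, and discussed the problem of adapting to it the arguments of \cite{EG23} which use crystalline lifts.
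One is thus led to the following question.
\begin{quote}
Does every $\rhob$ have an $F$-analytic crystalline lift? More generally, how many repetitions can one impose on the weights of a crystalline lift of $\rhob$, if no condition is put on their size?
\end{quote}

Our main theorem answers the first question negatively when $[F:\Qp] \geq 3$, and gives a general bound for the second.
To state it, let $V$ be a Hodge-Tate representation of $G_K$ of dimension $d$ over $\Qpb$, with weights $h_{\sigma,1}, \dots, h_{\sigma,d}$ at $\sigma: K \to \Qpb$.
We put
\[ \delta(V) = \sum_\sigma \#\{ (i,j) \mid i<j, \ h_{\sigma,i} \neq h_{\sigma,j} \}. \]
This is the dimension of the flag variety containing the Hodge filtration.
It depends only on the multiplicities of the weights, and it equals $\dim \Xred$ exactly when they are regular.

\begin{Theo*}
Let $L/K$ be a finite extension and let $\delta \geq 0$ be an integer.
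There is a closed substack of $\Xred$ of dimension at most $2\delta$ which contains every $\rhob$ having a lift $V$ such that $V|_{G_L}$ is semi-stable and $\delta(V) \leq \delta$.

In particular, if $[F:\Qp] \geq 3$ and $d \geq 2$, there is a dense open substack of $\Xred$ none of whose $\Fpb$-points has an $F$-analytic crystalline, or even semi-stable, lift.
\end{Theo*}

There is no hypothesis on $p$ or on the ramification of $K$.
The theorem also has content for $K=\Qp$.
For example, a general $\rhob$ of dimension $d \geq 5$ has no crystalline lift of weights $(k,0,\dots,0)$ for any integer $k$.

We remark that the difficulty lies in the uniformity in the weights.
For one Hodge type, the reductions form a closed substack of dimension $\delta(V)$ by \cite[Theorem 4.8.14]{EG23}.
But there are infinitely many Hodge types with given multiplicities, and a countable union of substacks of small dimension may well contain all the $\Fpb$-points.
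Nor can the obstruction be read from the semisimplification.
Indeed, every semisimple $\rhob$ has an $F$-analytic crystalline lift, obtained by inducing unramified twists of powers of Lubin-Tate characters from unramified extensions of $K$.

As far as we know, no $\rhob$ without an $F$-analytic crystalline lift was known for any $F$.
The closest earlier results are the following.
\begin{itemize}
\item For $d=2$, $p>2$ and $K/\Qp$ unramified, the loci of irregular Hodge types whose gaps are at most $p$ are described by Bellovin, Borade, Hilado, Kansal, Lee, Levin, Savitt and Wiersema \cite{BBH23}. The inclusions between such loci are studied further in \cite{KLS26}.
\item Potentially crystalline lifts of certain prescribed Hodge and inertial types are constructed by Gee, Herzig, Liu and Savitt \cite{GHLS17}.
\item Bhatt, Gee and Kisin \cite{BGK26} constrain the inertial weights of the reduction of a crystalline representation in terms of its Hodge-Tate weights.
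\item Caruso and Liu \cite{CL11} bound the ramification of torsion semi-stable representations. Their bound is independent of the rank, but tends to infinity with the weights.
\end{itemize}

The proof uses the $p$-adic differential equation attached to $V$ by Berger \cite{Ber02}.
It agrees with the $(\phi,\Gamma)$-module of $V$ away from the zeros of $t$, and it does not involve the Hodge filtration.
From it we deduce that the lattices in question lie in a quasi-compact part of the generic fiber of $\calX_d$.
This is a local counterpart of the fact that eigenforms of a fixed level are, modulo $p^m$, forms of bounded weight (see \cite{KRW16}).
Since $\Zp$ is compact, we may then pass to a limit in which the Sen polynomial is constant, and count dimensions by deformation theory.

We do not treat quadratic fields $F$, for which our bound is exactly $\dim \Xred$, and our substack depends on $L$.
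We do not know whether $2\delta$ can be replaced by $\delta$.

The paper is organized as follows.
Section \ref{2} recalls the valuations on overconvergent $(\phi,\Gamma)$-modules and contains the key estimate, Lemma \ref{key}.
In section \ref{3}, we apply it to Berger's differential equation and obtain the uniform overconvergence.
In section \ref{4}, we state the main theorem, bound the dimension of a family with constant Sen polynomial by reducing to the split case, and finish the proof.

\textit{Notation.}
We fix a prime $p$, finite extensions $L/K/\Qp$ in $\Qpb$, and an integer $d \geq 1$, and we put $f=[K:\Qp]$.
We write $H_K$ for the absolute Galois group of $K(\mu_{p^\infty})$, $\Gamma_K = G_K/H_K$, and $\chi$ for the cyclotomic character.
The letter $E$ denotes a varying finite extension of $\Qp$, with ring of integers $\calO_E$, uniformizer $\varpi$, residue field $k_E$ and ramification index $e$.
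A \emph{lattice} is a free $\calO_E$-module $T$ of rank $d$ with a continuous linear action of $G_K$.
We put $V=T[1/p]$ and $T^\vee = \Hom_{\calO_E}(T,\calO_E)$, and we call $V$ a lift of $T \otimes_{\calO_E} \Fpb$.
We say that $T$ is \emph{$L$-semi-stable} if $V|_{G_L}$ is semi-stable.
A \emph{constant} is a number depending only on $K$, $L$ and $d$; it is in particular independent of $E$ and $T$.
The valuation of a matrix is the minimum of the valuations of its entries.

\section{Review of overconvergent $(\phi,\Gamma)$-modules}
\label{2}

In this section, we first recall the rings of overconvergent periods and the valuations defined by a lattice.
We then prove an estimate for a semilinear operator which holds for all of its invariant valuations at once.

\subsection{Period rings and their valuations}
\label{21}

For the facts recalled here, see \cite{CC98}, \cite{Ber02}, \cite{Col08} and \cite[Chapter 1]{FF18}.

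Let $\tE$ be the tilt of $\mathbf{C}_p$, and let $\varepsilon \in \tE$ be a compatible system of primitive $p$-power roots of unity.
We normalize the valuation $v$ of $\tE$ by $v(\varepsilon-1)=1$, and put $X=[\varepsilon]-1$ and $t=\log(1+X)$.
For an integer $r \geq 2$, put
\[ \tA^r = \Big\{ x=\sum_{k \geq 0} p^k[x_k] \in W(\tE) \ \Big|\ v(x_k)+kr \to \infty \Big\}, \qquad w_r(x) = \min_k \, (v(x_k)+kr). \]
Then $w_r$ is a multiplicative $G_\Qp$-invariant valuation, for which $\tA^r$ is complete.
Its graded ring is the polynomial ring $(\gr \tE)[\overline{p}]$, and $X$ is a unit with $w_r(X)=1$.
For $x \in \bigcup_r \tA^r$, the number $w_r(x)$ is non-decreasing in $r$ and tends to $v(x \bmod p)$.

Let $\tR^r$ be the Fr\'echet completion of $\tA^r[1/p]$ for the $w_{r'}$ with $r' \geq r$.
The valuation $w_r$ extends to $\tR^r[1/t]$, and is finite on non-zero elements.
Frobenius gives bijections $\tA^r \to \tA^{pr}$ and $\tR^r \to \tR^{pr}$, and $w_{pr}(\phi x) = p\,w_r(x)$.

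Let $\bA_K \subseteq W(\tE)$ be Fontaine's ring and put $\bA_K^r = \bA_K \cap \tA^r$.
The ring $\bA^r_\Qp$ consists of the series $\sum_{m \in \Z} c_m X^m$ with $c_m \in \Zp$ and $m + r v_p(c_m) \to \infty$ as $m \to -\infty$, and $w_r$ is given on it by $\min_m (m+r v_p(c_m))$.
The closure $\calR^r$ of $\bA^r_\Qp[1/p]$ in $\tR^r$ is the ring of analytic functions on the annulus $0 < v_p(X) \leq 1/r$, and
\begin{equation}\label{decomp}
\calR^{pr} = \bigoplus_{i=0}^{p-1} (1+X)^i \phi(\calR^r).
\end{equation}
The ring $\bigcup_r \bA^r_K$ is finite \'etale and free over $\bigcup_r \bA^r_\Qp$.
We fix a basis $(a_l)$, with dual basis $(a_l^*)$ for the trace $\Tr$.
As soon as these elements lie in $\tA^r$, the family $(a_l)$ is a basis of $\bA_K^r$ over $\bA_\Qp^r$, and $(\phi a_l)$ is a basis of $\bA_K^{pr}$ over $\bA_\Qp^{pr}$.
We fix in the same way a basis $(b_l)$ for the field $L$.
We put $\Lambda^r = \calO_E \otimes_\Zp \bA^r_\Qp$ and $\calR^r_E = E \otimes_\Qp \calR^r$.

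Let $T$ be a lattice and $D(T) \subseteq (T \otimes_\Zp W(\tE))^{H_K}$ its \'etale $(\phi,\Gamma_K)$-module, with the usual left inverse $\psi$ of $\phi$.
Put
\[ D^r(T) = D(T) \cap (T \otimes_\Zp \tA^r), \qquad D^\dagger(T) = \bigcup_r D^r(T). \]
By the theorem of Cherbonnier and Colmez, $D^\dagger(T)$ is finite projective over $\calO_E \otimes \bigcup_r \bA_K^r$, its base change to $\calO_E \otimes \bA_K$ is $D(T)$, it is stable under $\psi$, and its dual is $D^\dagger(T^\vee)$.

We equip $V \otimes_\Qp \tR^r[1/t]$ with the tensor product valuation defined by $T$.
Explicitly, if $(\tau_i)$ lifts an $\Fp$-basis of $T/\varpi T$, then
\[ w_r\Big( \sum_{i} \sum_{j=0}^{e-1} \varpi^j \tau_i \otimes x_{ij} \Big) = \min_{i,j}\, \big( jr/e + w_r(x_{ij}) \big). \]
It is independent of the $\tau_i$, and hence invariant under $G_K$.
The pairing between $T$ and $T^\vee$ satisfies $w_r(\langle x,y \rangle) \geq w_r(x)+w_r(y)$.

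\begin{Lemm}\label{orth}
\begin{enumerate}
\item For $a \in \calR^r_E[1/t]$ and $x \in V \otimes \tR^r[1/t]$, we have $w_r(ax)=w_r(a)+w_r(x)$.
\item Every $\Lambda^r$-submodule $M \subseteq T \otimes \tA^r$ of finite rank has a basis $(e_j)$ such that $0 \leq w_r(e_j) < 1$ and $w_r(\sum c_j e_j) = \min_j (w_r(c_j)+w_r(e_j))$.
\end{enumerate}
\end{Lemm}

\begin{proof}
We have
\[ \gr \Lambda^r = k_E[\overline{\varpi}] \otimes_\Fp \Fp[\overline{X}^{\pm 1}], \qquad \gr(T \otimes \tA^r) = (T/\varpi T)[\overline{\varpi}] \otimes_\Fp \gr \tE. \]
Every graded module over $\Fp[\overline{X}^{\pm 1}]$ has a homogeneous basis, so the second module is graded free over $\gr \Lambda^r$.
This proves (1) for $a \in \Lambda^r$ and $x \in T \otimes \tA^r$.
The general case follows by inverting $p$, completing, and inverting $t$.

In a non-zero homogeneous element of $\gr \Lambda^r$, the coefficient of the highest power of $\overline{\varpi}$ is a unit.
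By Euclidean division, every homogeneous ideal is principal.
As over a principal ideal domain, it follows that a graded submodule of a graded free module is graded free.
Lift a homogeneous basis of $\gr M$ to elements $e_j \in M$.
They satisfy the stated formula for $w_r(\sum c_j e_j)$, so they are linearly independent and finite in number.
Thus $w_r$ takes a discrete set of values on $M$.
Since $\Lambda^r$ is complete, successive approximation shows that the $e_j$ generate $M$.
Finally we multiply each $e_j$ by a suitable power of $X$.
\end{proof}

\subsection{Operators preserving a valuation}
\label{22}

The next lemma is an analogue, for difference operators, of the effective bounds of Dwork and Robba \cite{DR80}.
Its proof is the classical comparison of a spectral radius with the Newton polygon of a cyclic vector; compare \cite[Chapter 6]{Ked10}.
The point is that no relation is assumed between the valuation on $W$ and the chosen generators.

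\begin{Lemm}\label{key}
Let $(\calF,w)$ be a valued field, $\lambda>0$, and $g$ an automorphism of $\calF$ such that $w(ga-a) \geq w(a)+\lambda$ for all $a$.
Let $W$ be an $\calF$-vector space with a semilinear action of $g$.
Assume that $W$ has generators $z_1,\dots,z_n$ such that $g z_j = \sum_i G_{ij} z_i$ with $w(G-1) \geq \lambda$.
Then, for every $g$-invariant valuation $w$ on $W$ satisfying $w(ax)=w(a)+w(x)$, we have
\[ w((g-1)^j x) \geq w(x) + (j-n+1)\lambda \qquad (x \in W,\ j \geq 0). \]
\end{Lemm}

\begin{proof}
Pulling back $w$, and allowing it to take the value $\infty$, we may assume that the $z_i$ form a basis.
Put $\eta=g-1$, so that $\eta(ay) = g(a)\eta(y)+\eta(a)y$.
Let $w_0$ be the valuation for which $(z_i)$ is orthonormal.
Then $w_0(\eta y) \geq w_0(y)+\lambda$ for all $y$.

Let $x \neq 0$, and let $\eta^m x = \sum_{i<m} c_i \eta^i x$ be the first linear relation among the $\eta^i x$.
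Thus $m \leq n$.
Put
\[ \mu = \min\Big( \lambda,\ \min_{i<m} \frac{w(c_i)}{m-i} \Big), \qquad w_1\Big( \sum_{i<m} u_i \eta^i x \Big) = \min_i\, (w(u_i)+i\mu). \]
On the span $W'$ of the $\eta^i x$, we have $w_1(\eta y) \geq w_1(y)+\mu$.

Suppose that $\mu<\lambda$.
Then $\eta$ induces a $\gr \calF$-linear endomorphism of degree $\mu$ of $\gr_{w_1} W'$.
It identifies this module with $(\gr \calF)[Z]/(P)$, where $P$ is monic of degree $m$, and $P \neq Z^m$ by the definition of $\mu$.
As $\gr \calF$ is a domain, $P$ divides no power of $Z$.
Hence $w_1(\eta^j x) = j\mu$ for all $j$.
On the other hand, $w_1-w_0$ is bounded below on $W' \setminus \{0\}$, as one sees by completing $(\eta^i x)_{i<m}$ to a basis of $W$.
This contradicts $w_0(\eta^j x) \geq w_0(x)+j\lambda$.

Therefore $\mu=\lambda$, and $\eta^j x = \sum_{i<m} c_{ij} \eta^i x$ with $w(c_{ij}) \geq (j-i)\lambda$.
The invariance of $w$ gives $w(\eta^i x) \geq w(x)$, and the lemma follows.
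\end{proof}

\section{Overconvergence uniform in the Hodge-Tate weights}
\label{3}

In this section, we first bound the operator $\psi$ by means of Berger's differential equation.
We then iterate $\psi$ to descend $D^\dagger(T)$ to a fixed annulus, and interpret the result on the stack $\calX_d$.
The descent plays the role of the normalized traces in the Tate-Sen method \cite{CC98}, \cite{BC08}.
The radius given by that method depends on the field cut out by $T$ modulo a power of $p$, which we do not control in advance.

\subsection{The differential equation and the operator $\psi$}
\label{31}

We begin by choosing some constants.
For large $k$, let $g_k \in \Gamma_L$ be the element with $\chi(g_k)=1+p^k$.
Each $\overline{b}_l = b_l \bmod p$ is a simple root of a polynomial $P$ over $\Fp((X))$.
The element $g_k \overline{b}_l$ is a root of $g_k P$, it tends to $\overline{b}_l$, and the coefficients of $g_kP-P$ have valuation at least $p^k-O(1)$.
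Hence $v(g_k \overline{b}_l - \overline{b}_l) \geq p^k - O(1)$.
We can therefore fix $k \geq 2$ such that, with $g=g_k$ and $\lambda = \frac{7}{8}p^k$, the matrix $G$ of $g$ on $(b_l)$ satisfies
\begin{equation}\label{small}
w_r(G-1) \geq \lambda, \qquad w_r(gX/X-1) \geq \lambda
\end{equation}
for all large $r$.
Put $n=d[L:\Qp]^2$, fix $j$ with $p^j \geq 8n$, and put
\[ h=g^{p^j}, \qquad q=p^{j+k}. \]
Then $\chi(h)-1 \in q\Z_p^\times$.
Finally, fix $r_0 \geq q$ such that \eqref{small} holds for $r \geq r_0$, and such that $(a_l)$, $(b_l)$ and their dual bases lie in $\tA^{r_0}$.

Let $T$ be an $L$-semi-stable lattice and put $\dst = \dst(V|_{G_L})$.
Let $\ell = \log X$, which is a polynomial variable over $\tR^r$, and put $\partial = d/d\ell$.
We use two results of \cite[\S 2.4, \S 3.2]{Ber02}.
First, $\dst \subseteq V \otimes \widetilde{\mathbf{B}}^+_{\log}[1/t]$, so that
\[ \dst \subseteq V \otimes \tR^r[1/t][\ell] \qquad \text{for every } r \geq 2, \]
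and $\partial$ acts on $\dst$ as a multiple of the monodromy operator.
Second, $D^\dagger(T|_{G_L})$, which contains $D^\dagger(T)$, lies in the span of $\dst$ over $\bigcup_r \sum_l b_l \calR^r[1/t][\ell]$; this is \cite[Proposition 3.7]{Ber02}.

Let $\nu = \sum_i (-\ell)^i \partial^i/i!$ be the map taking the constant term in $\ell$.

\begin{Defi}
For $r \geq r_0$, we define $\calN^r \subseteq (V \otimes \tR^r[1/t])^{H_L}$ as the $\calR^r_E[1/t]$-span of the elements $b_l\, \nu(x)$ with $x \in \dst$.
\end{Defi}

The union of the $\calN^r$ is the $p$-adic differential equation of $V|_{G_L}$ with $t$ inverted.
Taking constant terms in the second result above, we see that it contains $D^\dagger(T)$.
For $x \in \dst$ and $\gamma \in \Gamma_L$, we have
\begin{equation}\label{action}
\begin{aligned}
\gamma\, \nu(x) &= \nu\big( \exp(-\log(\gamma X/X)\,\partial)\, x \big), \\
\phi\, \nu(x) &= \nu\big( \exp(-p^{-1}\log(\phi X/X^p)\,\partial)\, \phi x \big),
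\end{aligned}
\end{equation}
where the two logarithms lie in $\calR^r$ and $\calR^{pr}$ respectively.
Thus $\calN^r$ is a $\Gamma_L$-stable $\bA_L^r$-module, and $\phi(\calN^r)$ generates $\calN^{pr}$.

\begin{Prop}\label{gamma}
For $r \geq r_0$ and $x \in \calN^r$, we have $w_r(hx-x) \geq w_r(x)+\frac{3}{4}q$.
\end{Prop}

\begin{proof}
We apply Lemma \ref{key} to the fraction field $\calF$ of $\calR_E^r$ and to $W = \calF \otimes \calN^r$.
The valuation $w_r$ extends to $W$ by Lemma \ref{orth}(1), and it is $g$-invariant.
The hypothesis on $\calF$ follows from \eqref{small}.
Since $\partial$ is nilpotent on $\dst$, there is an $E$-basis $(x_i)$ of $\dst$ in which its matrix is as small as we wish.
By \eqref{small} and \eqref{action}, the generators $b_l \nu(x_i)$ then satisfy the hypothesis on $W$, and there are at most $n$ of them.
Hence $(g-1)^{p^j}$ raises $w_r$ by at least $(p^j-n+1)\lambda \geq \frac{49}{64}q$.
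The difference $(h-1)-(g-1)^{p^j}$ lies in $p\Z[g]$, so it raises $w_r$ by at least $r \geq q$.
\end{proof}

\begin{Prop}\label{psi}
Let $r \geq r_0$ and $x \in D^{pr}(T) \cap \calN^{pr}$.
Then $\psi(x) \in D^r(T) \cap \calN^r$, and
\[ w_r(\psi x) \geq p^{-1} w_{pr}(x) - q. \]
\end{Prop}

\begin{proof}
Write $w=w_{pr}$, and put $\calN_i = (1+X)^i \phi(\calN^r)$ for $0 \leq i \leq p-1$.
By \eqref{decomp}, we have $\calN^{pr} = \sum_i \calN_i$.

Put $Q=(1+X)^{\chi(h)-1}$.
Since $r \geq q$, the element $Q-1$ is a unit of $\phi(\bA^r_\Qp)$, and $w(Q-1)=q$.
The operator
\[ \theta = (Q-1)^{-1}(h-1) \]
thus preserves each $\calN_i$, preserves $(T \otimes \tA^{pr})^{H_L}$, and lowers $w$ by at most $q$.
For $y=(1+X)^i\phi(z) \in \calN_i$, we have
\[ \theta y = \frac{Q^i-1}{Q-1}\, y + \frac{Q^i}{Q-1} (1+X)^i \phi(hz-z). \]
The first coefficient is congruent to $i$ modulo $Q-1$.
By Proposition \ref{gamma}, the second term has valuation at least $w(y)+\frac{3}{4}pq-q$.
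Therefore $\theta-i$ raises $w$ by at least $q/2$ on $\calN_i$.

Let $P_i \in \Zp[Z]$ be the polynomial of degree $p-1$ which is $1$ at $i$ and vanishes at the other points of $\{0,\dots,p-1\}$.
Then $P_i(\theta)-1$ on $\calN_i$, and $P_i(\theta)$ on $\calN_{i'}$ for $i' \neq i$, raise $w$ by at least $q/2$.
Take any $y=\sum_i y_i$ with $y_i \in \calN_i$ not all zero, and choose $i$ with $w(y_i)$ minimal.
Then $w(P_i(\theta)y-y_i) > w(y_i)$, and so
\begin{equation}\label{proj}
\min_{i'} w(y_{i'}) = w(P_i(\theta)y) \geq w(y)-(p-1)q.
\end{equation}
In particular the sum of the $\calN_i$ is direct.
The same estimates show that $P_0(\theta)^{p^m}y$ tends to $y_0$ for $w$ as $m \to \infty$.

Now write $x=\sum_i (1+X)^i\phi(z_i)$ with $z_i \in \calN^r$.
The elements $P_0(\theta)^{p^m}x$ lie in the complete module $T \otimes \tA^{pr}$, and hence so does their limit $\phi(z_0)$.
Thus $z_0 \in T \otimes \tA^r$, and \eqref{proj} gives $w_r(z_0) \geq p^{-1}w(x)-q$.
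The elements $\psi((1+X)^{-i}x)$ belong to $D^\dagger(T)$, hence to $\calN^{r'}$ for some $r' \geq r$.
The directness of the sum for $r'$ shows that $z_0=\psi(x)$.
\end{proof}

\subsection{Bounded bases}
\label{32}

From now on we put $r=r_0$.

\begin{Lemm}\label{frame}
Let $T$ be an $L$-semi-stable lattice.
There are finitely many $y_\alpha \in D^r(T)$ and $y_\alpha^\vee \in D^r(T^\vee)$, all of valuation $w_r \geq -3q$, such that $\sum_\alpha y_\alpha \otimes y_\alpha^\vee = \mathrm{id}_T$ in $D(\End T)$.
\end{Lemm}

\begin{proof}
The identity has such an expression with $y_\alpha \in D^\dagger(T)$ and $y_\alpha^\vee \in D^\dagger(T^\vee)$.
For all large $m$, these elements lie in $D^{p^m r} \cap \calN^{p^m r}$, formed for $T$ and $T^\vee$ respectively.
They satisfy $w_{p^m r} \geq -c$, where $c$ depends on $T$ but not on $m$.
We have $\psi(\mathrm{id}_T)=\mathrm{id}_T$ and
\[ \psi(y \otimes y^\vee) = \sum_{i=0}^{p-1} \psi((1+X)^{-i}y) \otimes \psi((1+X)^i y^\vee). \]
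We apply this formula $m$ times.
By Proposition \ref{psi}, we get an expression of $\mathrm{id}_T$ by elements of $D^r$ of valuation at least $-cp^{-m}-q(1+p^{-1}+\cdots)$.
This is at least $-3q$ for large $m$.
\end{proof}

\begin{Theo}\label{bounded}
There are a constant $C$ and open subgroups $\Gamma^{(m)} \subseteq \Gamma_K$ for $m \geq 1$, depending only on $K$, $L$ and $d$, with the following property.
For every $L$-semi-stable lattice $T$, the module $D(T)/p$ has a basis over $(\calO_E/p)((X))$ in which
\begin{enumerate}
\item the matrix of $\phi$, its inverse, the matrices of all $\gamma \in \Gamma_K$, and the matrices of multiplication by the $a_l$ have poles of order at most $C$;
\item the matrices of the elements of $\Gamma^{(m)}$ are congruent to $1$ modulo $X^m$.
\end{enumerate}
\end{Theo}

\begin{proof}
By Lemma \ref{frame}, every $x \in D(T)$ satisfies
\begin{equation}\label{expand}
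x = \sum_{\alpha,l} \Tr\big( a_l^* \langle x,y_\alpha^\vee \rangle \big)\, a_l y_\alpha.
\end{equation}
The coefficients lie in $\Lambda^r$ when $x \in D^r(T)$.
Hence $D^r(T)$ is finite projective over $\Lambda^r$, and its base change to $\calO_E \otimes \bA_\Qp$ is $D(T)$.
It is generated by the $a_l y_\alpha$, so the construction of the $y_\alpha$ shows that it is contained in $\calN^r$.
Let $(e_j)$ be a basis of $D^r(T)$ as in Lemma \ref{orth}(2).

The coordinates of $a_l y_\alpha$ in this basis have $w_r$ bounded below by a constant.
By \eqref{expand}, there is thus a constant $C'$ such that the coordinates of any $x \in D^{pr}(T)$ satisfy $w_{pr} \geq w_{pr}(x)-C'$.
Formula \eqref{expand} remains true when $a_l, a_l^*, y_\alpha, y_\alpha^\vee$ are replaced by their images under $\phi$.
So, after enlarging $C'$, the same bound holds for the coordinates of $x$ in the basis $(\phi e_j)$.
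We apply these bounds to $\phi e_j$, $e_j$, $\gamma e_j$ and $a_l e_j$.
It follows that all the matrices in (1) satisfy $w_{pr} \geq -C''$ for a constant $C''$.
In a series with $w_{pr} \geq -C''$, the coefficient of $X^i$ is divisible by $p$ for $i \leq -C''-pr$.
This proves (1).

By Proposition \ref{gamma} and induction on $i$, the operator $h^{p^i}-1$ raises $w_r$ on $D^r(T)$ by at least $\frac{3}{4}(i+1)q$.
The same is true of $\gamma-1$ for every power $\gamma$ of $h^{p^i}$.
By the orthogonality of $(e_j)$, the matrix of such a $\gamma$ is congruent to $1$ modulo $(p,X^m)$ as soon as $\frac{3}{4}(i+1)q \geq m+r+1$.
By continuity, (2) holds for the closure $\Gamma^{(m)}$ of the group generated by $h^{p^i}$.
\end{proof}

We recall from \cite[Theorem 1.2.1]{EG23} that $\calX_d$ is a Noetherian formal algebraic stack over $\Spf \Zp$, and that $\Xred$ is of finite presentation over $\Fp$.
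Its points over a $p$-adically complete ring $B$ are the projective \'etale $(\phi,\Gamma_K)$-modules of rank $d$ with coefficients in $B$.
When $B$ is finite over $\Zp$, these are equivalent to Galois representations.

We extend scalars to the ring of integers $\calO$ of a finite extension of $\Qp$ containing all the conjugates of $K$.
We fix a morphism
\[ \Spf A \to \calX_d \]
which is representable by algebraic spaces, surjective, and smooth of constant relative dimension $n_A$, where $A$ is a Noetherian adic $\calO$-algebra.
Let $I$ be its largest ideal of definition, so that $A/I$ is of finite type over $\Fp$.
A continuous homomorphism $x: A \to \calO_E$ of $\calO$-algebras defines a lattice $T_x$, and we put $V_x=T_x[1/p]$.

\begin{Coro}\label{qc}
There is an integer $N$ such that $x(I^N) \subseteq p\calO_E$ for every $E$ and every $x: A \to \calO_E$ for which $T_x$ is $L$-semi-stable.
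\end{Coro}

\begin{proof}
Let $B=\prod_x B_x$ be the product of the rings $B_x=\calO_E/p$ over all such $x$.
Then $B((X))$ is the subring of $\prod_x B_x((X))$ formed by the families with bounded poles.
By Theorem \ref{bounded}(1), the matrices attached to the $T_x$ define a free $B((X))$-module $M$ with an action of
\[ \bA_{K,B} = (\bA_K/p) \otimes_{\Fp((X))} B((X)), \]
an \'etale Frobenius, and an action of $\Gamma_K$.
Indeed, all the required identities can be checked in each factor.
The action of $\Gamma_K$ is continuous by Theorem \ref{bounded}(2).
The module $M$ is projective over $\bA_{K,B}$, since this ring is finite \'etale over $B((X))$.
Its rank is $d$, since the idempotent of the locus of any other rank vanishes in each factor.
We obtain a morphism $\Spec B \to \calX_d$.

The fiber product $Y=\Spec B \times_{\calX_d} \Spf A$ is a quasi-compact algebraic space.
Hence $Y \to \Spf A$ factors through $\Spec A/I^N$ for some $N$.
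Each morphism $x \bmod p: \Spec B_x \to \Spf A$ factors through $Y$, which gives the assertion.
\end{proof}

\section{Dimension of the locus of irregular lifts}
\label{4}

In this section, we state the main result and its consequences.
The next two subsections bound the dimension of a family with constant Sen polynomial, and the last one combines this bound with Corollary \ref{qc}.

\subsection{Statement of main result}
\label{41}

For $\delta \geq 0$, let $\Sigma(L,\delta)$ be the set of points $T \otimes_{\calO_E} \Fpb$ of $\Xred$, where $E$ is arbitrary and $T$ runs over the $L$-semi-stable lattices with $\delta(T[1/p]) \leq \delta$.

\begin{Theo}\label{main}
The Zariski closure of $\Sigma(L,\delta)$ in $\Xred$ has dimension at most $2\delta$.
\end{Theo}

\begin{Coro}\label{cor}
Let $d \geq 2$.
There is a dense open substack $\mathcal{U} \subseteq \Xred$ such that, for every $\rhob \in \mathcal{U}(\Fpb)$ and every lift $V$ of $\rhob$ which is semi-stable over $L$, we have $\delta(V) \geq fd(d-1)/4$.
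In particular, the following hold for such a lift.
\begin{enumerate}
\item It is not $F$-analytic for any $F \subseteq K$ with $[F:\Qp] \geq 3$.
\item If $d=2$, its two weights are distinct for at least half of the embeddings.
\item If $d \geq 5$, there is an embedding at which no weight has multiplicity $d-1$ or more.
\end{enumerate}
\end{Coro}

\begin{proof}
Let $\delta$ be the largest integer smaller than $fd(d-1)/4$, and let $\mathcal{U}$ be the complement of the closure of $\Sigma(L,\delta)$.
It is dense by Theorem \ref{main}, because $\Xred$ is equidimensional of dimension $fd(d-1)/2$ by \cite[Theorem 1.2.1]{EG23}.
An $F$-analytic representation satisfies $\delta(V) \leq [K:F]d(d-1)/2$, which gives (1).
For $d=2$, the number $\delta(V)$ counts the embeddings with distinct weights, which gives (2).
If (3) failed, we would have $\delta(V) \leq f(d-1) < fd(d-1)/4$.
\end{proof}

\begin{Rema}
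There are only finitely many tame inertial types of dimension $d$.
For a suitable $L$, the corollary therefore applies to all the tamely potentially semi-stable lifts at once.
\end{Rema}

Before the proof, we formulate the dimension bound which we need.
In the rest of the paper, $\calR$ denotes the Robba ring of $K$ with coefficients in $E$, and we enlarge $E$ freely.
We use the cohomology of $(\phi,\Gamma_K)$-modules over $\calR$, with its Euler characteristic formula, its Tate duality and its comparison with Galois cohomology \cite{Liu08}.
We write $h^i$ for the $E$-dimension of $H^i$.

A $(\phi,\Gamma_K)$-module $D$ of rank $d$ has a Sen operator at each embedding of $K$ (see \cite[\S 6.2]{KPX14}).
Together they give an element $\Theta$ of $\mathfrak{g}=\prod_\sigma \mathfrak{gl}_d$, well defined up to conjugation.
We define $2\delta(D)$ as the dimension of its conjugacy class, that is, the rank of $\operatorname{ad}\Theta$.
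For Hodge-Tate representations this agrees with the definition in section \ref{1}.

Consider a family of such modules over a rigid space $U$.
For a tuple $c=(c_\sigma)$ of monic polynomials of degree $d$, let $U(c,\delta)$ be the Zariski closed subset of the points $x$ at which the Sen polynomials are the $c_\sigma$ and $\delta(D_x) \leq \delta$.
For a classical point $x$, let $\calE_x$ be the $(\phi,\Gamma_K)$-module of $\calR$-linear endomorphisms of $D_x$.
Let $\kappa_x: T_xU \to H^1(\calE_x)$ be the map classifying first order deformations, and put
\[ n_x = \dim \ker \kappa_x + h^0(\calE_x). \]

\begin{Prop}\label{sen}
For every classical point $x$ of $U(c,\delta)$, we have $\dim_x U(c,\delta) \leq n_x+2\delta$.
\end{Prop}

For $d=2$ and $K=\Qp$, the flatness of a closely related map is studied by Wu \cite{Wu24}.

\subsection{Proof for split case}
\label{42}

We say that $D$ is \emph{split} if it is a direct sum of absolutely irreducible $(\phi,\Gamma_K)$-modules.
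In this subsection we prove Proposition \ref{sen} when $D_x$ is split.

For any $D$, with module of endomorphisms $\calE$, let $H^1_!$ be the image of $H^1(t\calE)$ in $H^1(\calE)$.
The space $H^0(\calE/t\calE)$ is a form of the centralizer of $\Theta$, so it has dimension $fd^2-2\delta(D)$.
The long exact sequence of $t\calE \subseteq \calE$ and the Euler characteristic formula for $t\calE$ give
\begin{equation}\label{euler}
\dim H^1_! = 2\delta(D)+h^0(\calE)+h^2(t\calE).
\end{equation}
Since $t\calE$ is a two-sided ideal of $\calE$, the cup product $H^1(t\calE) \times H^1(t\calE) \to H^2(t\calE)$ factors through $H^1_! \times H^1_!$.
We put
\[ \calC = \{ u \in H^1_! \mid u \cup u = 0 \text{ in } H^2(t\calE) \}. \]

The next lemma is reduced to a count of orbits, as in Kisin's computation of the dimension of the space of $(\phi,N)$-modules \cite[\S 3.1]{Kis08}.

\begin{Lemm}\label{cone}
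If $D$ is split, then $\dim \calC \leq 2\delta(D)+h^0(\calE)$.
\end{Lemm}

\begin{proof}
Let $\calL = t^{-1}\calR(1)$.
It has a $\Gamma_K$-invariant basis on which $\phi$ acts by $p^{-1}$, so $H^0(\calL^{\otimes i}[1/t])=0$ for $i \neq 0$.
Put $M=D[1/t]$, and consider the spaces of $(\phi,\Gamma_K)$-equivariant maps
\[ \gh=\Hom(M,M), \qquad \gn=\Hom(M \otimes \calL,M), \qquad \gn'=\Hom(M,M \otimes \calL). \]
By Tate duality, the dual of $H^2(t\calE)$ is the subspace $\gn'_0=\Hom(D,D \otimes \calL)$ of $\gn'$.
Thus $\calC$ is cut out by the quadratic forms
\[ Q_{N'}(u)=\Tr(N' \cdot u \cup u) \in H^2(t\calL)=H^2(G_K,E(1)) = E \qquad (N' \in \gn'_0). \]

A non-zero map $D_1[1/t] \to D_2[1/t]$, with $D_1$ and $D_2$ absolutely irreducible, is an isomorphism.
Indeed, it is injective, the two ranks agree, and its determinant is a unit of $\calR[1/t]$ by \cite[Corollary 6.2.9]{KPX14}.
An endomorphism of $D_1[1/t]$ has its characteristic polynomial over $E$, and hence is a scalar.
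Moreover $D_1[1/t]$ is not isomorphic to its twist by $\calL^{\otimes i}$ for $i \neq 0$, as one sees on determinants.
It follows that the trace pairing between $\gn$ and $\gn'$ is perfect.
It also follows that $\gn$ is the space of representations, of a given dimension vector, of a disjoint union of linearly oriented quivers of type $A$, and that $\gh^\times$ is the group of changes of bases.
So $\gh^\times$ has finitely many orbits on $\gn$, and the variety
\[ \{ (Y,N) \in \gh \times \gn \mid [Y,N]=0 \} \]
has dimension $\dim \gh$.
In other words, the forms $\Tr(N'[Y,N])$, for $N'$ in a basis of $\gn'$, are a regular sequence.
Those with $N' \in \gn'_0$ therefore cut out a cone of pure codimension $h^2(t\calE)$ in $\gh \times \gn$.

Take $m \geq 1$ so large that each $Y \in \gh$ defines a map $t^m\calR \to t\calE$, and each $N \in \gn$ a map $t^m\calL \to t\calE$.
A non-zero unramified class in $H^1(G_K,E)$ vanishes in $H^1(\calR/t^m)=H^1(G_K,E \otimes \mathbf{B}^+_{\mathrm{dR}}/t^m)$, so it lifts to $u_1 \in H^1(t^m\calR)$.
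The Kummer class of $p$ in $H^1(t\calL)$ lifts to $u_2 \in H^1(t^m\calL)$, because $t\calL/t^m\calL$ has no Sen weight zero and so has no cohomology.
By local class field theory, the image $\beta$ of $u_1 \cup u_2$ in $H^2(t\calL)$ is not zero.
Consider the linear map
\[ \iota: \gh \times \gn \to H^1_!, \qquad (Y,N) \mapsto Y_*u_1+N_*u_2. \]
The elements $\Tr(N'Y^2)$ and $\Tr(N'N^2)$ lie in $H^0(\calL^{\otimes \pm 1}[1/t])=0$.
Since $u_2 \cup u_1=-u_1 \cup u_2$, we obtain
\[ Q_{N'}(\iota(Y,N)) = \beta \Tr(N'[Y,N]). \]
Hence $\iota^{-1}(\calC)$ has pure codimension $h^2(t\calE)$.
Every component of $\calC$ contains $0$, so its codimension is at least that of its inverse image under $\iota$.
The lemma now follows from \eqref{euler}.
\end{proof}

\begin{Lemm}\label{tangentcone}
For every classical point $x$ of $U(c,\delta)$, we have
\[ \dim_x U(c,\delta) \leq 2\delta-2\delta(D_x)+\dim \ker \kappa_x+\dim \calC, \]
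where $\calC$ is the cone attached to $D_x$.
\end{Lemm}

\begin{proof}
Write $D=D_x$, let $\Theta_0$ be its Sen operator, and let $R$ be the completed local ring of $U$ at $x$.
Choose a complement $\mathfrak{s}$ of $[\mathfrak{g},\Theta_0]$ in $\mathfrak{g}$.
The conjugation map $\prod_\sigma \GL_d \times (\Theta_0+\mathfrak{s}) \to \mathfrak{g}$ is smooth at $(1,\Theta_0)$.
Hence the Sen operator over $R$ is conjugate, by a matrix congruent to $1$, to $\Theta_0+s$ with $s \in \gm_R \otimes \mathfrak{s}$.

The elements of $\mathfrak{g}$ with characteristic polynomials $c$ and with conjugacy class of dimension at most $2\delta$ form a finite union of classes.
By the same smoothness, this union meets $\Theta_0+\mathfrak{s}$ in dimension at most $2\delta-2\delta(D)$ at $\Theta_0$.
Therefore
\[ \dim_x U(c,\delta) \leq 2\delta-2\delta(D)+\dim R', \]
where $R'$ is the quotient of $R$ by the coordinates of $s$.

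Let $\gm$ be the maximal ideal of $R'$, put $B=R'/\gm^3$, and let $D_B$ be the deformation of $D$ over $B$.
The Sen modules of $D_B$ and $D \otimes B$ are isomorphic by a map which lifts the identity and commutes with the Sen operators.
This map commutes with an open subgroup of $\Gamma_K$, and after averaging it commutes with $\Gamma_K$.
We get an isomorphism $D_B/t \cong (D/t) \otimes B$ of $(\phi,\Gamma_K)$-modules.
Lift it to an $\calR \otimes B$-linear isomorphism $D_B \cong D \otimes B$ which is the identity modulo $\gm$.
The two actions of $\phi$ and $\Gamma_K$ then differ by a $1$-cochain $z$ with values in $t\calE \otimes \gm/\gm^3$, and $dz+z \cup z=0$.

The reduction of $z$ modulo $\gm^2$ is a cocycle, whose class $z_1 \in H^1(t\calE) \otimes \gm/\gm^2$ lifts the restriction of $\kappa_x$ to the tangent space of $R'$.
The equation also gives $z_1 \cup z_1=0$ in $H^2(t\calE) \otimes \gm^2/\gm^3$.
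This says that the tangent cone of $R'$ is contained in $\kappa_x^{-1}(\calC)$.
Hence $\dim R' \leq \dim \ker \kappa_x+\dim \calC$.
\end{proof}

Lemmas \ref{cone} and \ref{tangentcone} prove Proposition \ref{sen} when $D_x$ is split.

\subsection{Reduction to split case}
\label{43}

We use the theorem of Mikami \cite{Mik26} that the stack $\mathfrak{X}_d$ of $(\phi,\Gamma_K)$-modules of rank $d$ over the Robba ring is a rigid analytic Artin stack.
In particular, it admits a smooth surjection from a rigid space.

\begin{proof}[Proof of Proposition \ref{sen}]
Choose a filtration of $D=D_x$ by saturated $(\phi,\Gamma_K)$-submodules with absolutely irreducible quotients, and let $D_0$ be its graded module.
Split the filtration $\calR$-linearly, and conjugate $\phi$ and $\Gamma_K$ by the corresponding cocharacter.
This gives a family over the unit disc whose fiber is $D_0$ at the origin and is isomorphic to $D$ elsewhere.

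Let $U' \to \mathfrak{X}_d$ be a smooth surjection.
After enlarging $E$, the family lifts to $U'$ near the origin.
We get a point $y_0 \in U'$ over $D_0$ which is a limit of points $y$ over $D$.
All these points lie in the closed set $U'(c,\delta)$.
If $n'$ is the relative dimension of $U' \to \mathfrak{X}_d$ near $y_0$, then $n_{y_0}=n_y=n'$.
By the split case and the upper semicontinuity of the local dimension,
\begin{equation}\label{versal}
\dim_y U'(c,\delta) \leq \dim_{y_0} U'(c,\delta) \leq n'+2\delta
\end{equation}
for $y$ close to $y_0$.

Let $R_D$ be the minimal versal deformation ring of $D$, and let $J \subseteq R_D$ be the ideal expressing the conditions on the Sen polynomials and on the rank of $\operatorname{ad}\Theta$.
By smoothness, the completed local ring of $U'$ at $y$ is a power series ring over $R_D$ in $n'-h^0(\calE_x)$ variables.
So \eqref{versal} gives $\dim R_D/J \leq h^0(\calE_x)+2\delta$.
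The completed local ring of $U$ at $x$ is a quotient of a power series ring over $R_D$ in $\dim \ker \kappa_x$ variables, and $J$ cuts out $U(c,\delta)$ in it.
The proposition follows.
\end{proof}

\begin{Rema}
This is the only use of \cite{Mik26}.
For any $D$, d\'evissage bounds $h^2(t\calE)$ by the dimension of the space $\gn'$ attached to $D_0$, which is at most $d^2/4$.
Hence \eqref{euler} and Lemma \ref{tangentcone} alone give Theorem \ref{main} with the bound $2\delta+\lfloor d^2/4 \rfloor$.
For $K=F$, this already proves Corollary \ref{cor}(1) unless $(d,f)=(2,3)$.
\end{Rema}

\subsection{Proof of main result}
\label{44}

We return to the chart $\Spf A \to \calX_d$ of subsection \ref{32}.
Let $N$ be as in Corollary \ref{qc}, and let $\pi_1,\dots,\pi_s$ generate $I^N$.
Let $A^\circ$ be the $p$-adic completion of $A[Z_1,\dots,Z_s]/(pZ_i-\pi_i)$.
It is topologically of finite type over $\calO$, and $A \to A^\circ$ is continuous.
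We put $\mathcal{A}=A^\circ[1/p]$ and $S=\Sp \mathcal{A}$.

Porat \cite{Por22} proved that, over a $\Zp$-algebra topologically of finite type, scalar extension is an equivalence between overconvergent and ordinary projective \'etale $(\phi,\Gamma_K)$-modules.
The morphism $\Spf A^\circ \to \calX_d$ therefore gives a family of $(\phi,\Gamma_K)$-modules over the Robba ring on $S$.
Its fibers, and their first order deformations, are those attached to the corresponding Galois representations.

\begin{Lemm}\label{chart}
For every $c$, we have $\dim S(c,\delta) \leq n_A+2\delta$.
\end{Lemm}

\begin{proof}
A classical point of $S$ gives a homomorphism $x: A \to \calO_E$.
The fiber product $P=\Spf A \times_{\calX_d} \Spf \calO_E$ is smooth of relative dimension $n_A$ over $\calO_E$, and $x$ defines a section of it.
A tangent vector of $P$ along this section is a tangent vector of $\Spf A$ together with a trivialization of the induced deformation of the lattice.
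After inverting $p$, we get an exact sequence
\[ 0 \to H^0(G_K,\End V_x) \to E^{n_A} \to T_xS \xrightarrow{\kappa_x} H^1(G_K,\End V_x). \]
Thus $n_x=n_A$, and Proposition \ref{sen} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Xi$ be the set of all $x: A \to \calO_E$, for all $E \subseteq \Qpb$, such that $V_x$ is semi-stable over $L$ and $\delta(V_x) \leq \delta$.
We write $\overline{x} \in \Spec A/I$ for the reduction of $x$.
By formal smoothness, every closed point of $\Spec A/I$ over $\Sigma(L,\delta)$ is of the form $\overline{x}$ with $x \in \Xi$.
The map $\Spec A/I \to \Xred$ is open, so the closure of the $\overline{x}$ is the inverse image of the closure of $\Sigma(L,\delta)$.
Let $Y$ be one of its irreducible components, and put $m=\dim Y$.
It suffices to prove that $m \leq n_A+2\delta$.

For $a \in A$ not vanishing identically on $Y$, the set of $x \in \Xi$ with $\overline{x} \in Y$ and $a(\overline{x}) \neq 0$ is not empty.
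These sets are stable under finite intersections, and we choose an ultrafilter on $\Xi$ containing them.
By Corollary \ref{qc}, every $x \in \Xi$ extends to $A^\circ$.
Taking limits along the ultrafilter, we define
\[ \|a\| = \lim_x |x(a)| \qquad (a \in \mathcal{A}). \]
This is a bounded multiplicative seminorm on $\mathcal{A}$.
Let $\mathfrak{p}$ be its kernel.

We first show that $\dim \mathcal{A}/\mathfrak{p} \geq m$.
Choose $u_1,\dots,u_m \in A$ whose restrictions to $Y$ are algebraically independent over the residue field of $\calO$.
If a polynomial $P$ over $\calO$ has non-zero reduction, then $\|P(u_1,\dots,u_m)\|=1$ by the choice of the ultrafilter.
The supremum norm of $\mathcal{A}/\mathfrak{p}$ is at least $\|\cdot\|$, and the $u_i$ are power-bounded.
So their images in the canonical reduction of $\mathcal{A}/\mathfrak{p}$ are algebraically independent.
This reduction is a finitely generated algebra of the same dimension as $\mathcal{A}/\mathfrak{p}$, which proves the claim.

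Next, each coefficient $b \in \mathcal{A}$ of the Sen polynomials takes integer values on $\Xi$.
Since $\Zp$ is compact, these values have a limit $b_\infty \in \Zp$ along the ultrafilter, and then $b-b_\infty \in \mathfrak{p}$.
The functions which vanish on the closed set $\{ x \in S \mid \delta(D_x) \leq \delta \}$ vanish on $\Xi$, so they also lie in $\mathfrak{p}$.
Hence $\Sp(\mathcal{A}/\mathfrak{p}) \subseteq S(c,\delta)$, where $c$ is the tuple of polynomials with coefficients $b_\infty$.
By Lemma \ref{chart}, we conclude that
\[ m \leq \dim \mathcal{A}/\mathfrak{p} \leq \dim S(c,\delta) \leq n_A+2\delta. \qedhere \]
\end{proof}

\end{document}
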